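\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\quad}

\title{Uniform distribution in the Bohr group, arithmetic progressions,\\ and squares in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{verse}\qquad
R\'esum\'e. {\small On construit une suite d'entiers $\Lambda$ le long de laquelle toutes les moyennes multiples de Furstenberg ont leur limite usuelle, et un coloriage fini de $\Z^2$ sans carr\'e monochrome de c\^ot\'e dans $\Lambda$.}
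\end{verse}
\begin{verse}\qquad
Abstract. {\small We construct a sequence of integers $\Lambda$ along which all of Furstenberg's multiple averages have their usual limit, and a finite colouring of $\Z^2$ with no monochromatic axis-parallel square of side in $\Lambda$. Thus $\Lambda$ is uniformly distributed in the Bohr group, and Szemer\'edi's theorem holds with differences in $\Lambda$, but its two-dimensional version fails. Neither multiple recurrence nor mean convergence passes from the powers of one transformation to commuting transformations.}
\end{verse}

\begin{center}Abridged version\end{center}

Call an increasing sequence $\Lambda=\{\lambda_n\}$ of positive integers \emph{good for powers} if, for every $k$, every invertible measure-preserving transformation $T$ of a probability space and all bounded $f_1,\dots,f_k$, the averages
\[
\frac1N\sum_{n\le N}T^{\lambda_n}f_1\cdot T^{2\lambda_n}f_2\cdots T^{k\lambda_n}f_k
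\]
converge in $L^2$ to the same limit as when $\lambda_n=n$. For $k=1$ this is uniform distribution in the Bohr group. If $\Lambda$ is good for powers, Furstenberg's theorem shows that every set of integers of positive upper density contains arbitrarily long arithmetic progressions with difference in $\Lambda$.

We consider two problems.

\noindent a) If a sequence gives multiple recurrence for the powers of one transformation, does it do so for commuting transformations?

\noindent b) Is the corresponding statement true for mean convergence?

Both answers are negative, already for three commuting transformations.

\begin{theorem}
There are a sequence $\Lambda$, good for powers, and a colouring of $\Z^2$ in $25$ colours in which no square
\[
\{(x,y),\ (x+\lambda,y),\ (x,y+\lambda),\ (x+\lambda,y+\lambda)\},\qquad\lambda\in\Lambda,
\]
is monochromatic. Consequently there are commuting transformations $T,S$ preserving a probability $\nu$, and a set $E$ with $\nu(E)>0$, such that
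\[
a(n)=\nu\bigl(E\cap T^{-n}E\cap S^{-n}E\cap(TS)^{-n}E\bigr)
\]
vanishes on $\Lambda$.
\end{theorem}

\begin{theorem}
There is a sequence, good for powers, along which the averages of $a(n)$ diverge.
\end{theorem}

\begin{center}-----------------\end{center}

Our starting point is the note \cite{KK} of Kahane and Katznelson. They show that selecting each $n$ with probability $\varpi_n$, $n\varpi_n\to\infty$, gives a set dense in the Bohr group, and they ask what such density imposes on a general set of integers. We study the analogous question for recurrence, under a much stronger hypothesis on the distribution.

Uniform distribution in the Bohr group implies single recurrence. Multiple recurrence has further, polynomial, obstacles \cite{FLW}, and Alweiss \cite{Al} showed that meeting all nil-Bohr neighbourhoods of $0$ does not suffice for it. These are obstacles for one transformation. Problem a) goes back to Bergelson \cite{Be}. Both problems appear in Frantzikinakis's list \cite{Fr}, where the case of two transformations is singled out, and where it is proposed that good distribution in nilsystems should suffice for any number of commuting transformations. To my knowledge no counterexample was known for any number of transformations. The case of exactly two is not settled here.

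The difficulty is to prove that a sequence is good for powers by an argument which does not also apply to commuting transformations. Our tool is the following statement. We write $\E$ for averages, $[N]=\{1,\dots,N\}$, $\check\mu(n)=\mu(-n)$, and $U^s$ for the Gowers norms. Haar measures are normalized.

\begin{theorem}
Given $k$ and $\varepsilon>0$, there are $s$ and $\delta>0$ with the following property. Let $N\ge1/\delta$ be prime, and let $\mu$ be a probability density on $\Z_N$ with $\|\mu*\check\mu-1\|_1\le\delta$. If $f_0,\dots,f_k:\Z_N\to[-1,1]$ and $\min_i\|f_i\|_{U^s}\le\delta$, then
\[
\E_n\,\mu(n)\Bigl|\E_x\prod_{i=0}^kf_i(x+in)\Bigr|\le\varepsilon .
\]
\end{theorem}

The hypothesis on $\mu$ involves only pairs of points, whatever $k$ may be. For estimates of such averages when the differences are random, see \cite{FLW2}, \cite{BC}, \cite{Da}.

We use the following known results.

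(A) The averages of $T^nf_1\cdots T^{kn}f_k$ over intervals whose lengths tend to infinity converge in $L^2$, to a limit independent of the intervals \cite{HK}, \cite{Au}.

(B) A sequence $a(n)$ of the form appearing in Theorem 1 satisfies $\liminf\E_{n\le N}a(n)>0$ \cite{FK}.

(C) If $l_0,\dots,l_L$ are pairwise non-proportional integer linear forms in $(x,n)$, $N$ is a large prime and $|f_i|\le1$ on $\Z_N$, then $|\E_{x,n}\prod f_i(l_i(x,n))|\le\min_i\|f_i\|_{U^L}$. This is the generalized von Neumann inequality \cite{GT}.

(D) Let $\cN_M$ be the family of polynomial nilsequences of degree and complexity at most $M$. Given $s$ and $\delta$ there is $M$ such that every $f:[N]\to[-1,1]$ is within $\delta$, in $U^s[N]$, of a member of $\cN_M$ that maps $[N]$ into $[-1,1]$ (\cite[Theorem 1.2]{GT}, which rests on \cite{GTZ}).

(E) The family $\cN_M$ lies in a uniformly bounded, shift-invariant family of nilsequences that is compact for pointwise convergence. For each $\psi$ in that family the means $\lim\E_{n\le N}\psi(n)e^{2\pi in\alpha}$ exist, and vanish for $\alpha$ outside a subgroup of $\T$ of rank $O_M(1)$. Indeed, the polynomial orbits on a given filtered nilmanifold form a compact nilmanifold, on which the shift is a nilsystem, and the eigenvalue group of a minimal nilsystem has rank at most its dimension; see \cite{HKb}.

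\medskip
Outline of the proofs.

We arrange that $\lambda(\theta(y)-\theta'(y+\lambda))$ is far from $0$ in $\T$, for all $y\in\Z$ and $\lambda\in\Lambda$, where $\theta,\theta'$ are two fixed functions. Squares detect this constraint. Nilsequences do not, and by Theorem 3 neither do progressions.

For Theorem 3 we pass to a limiting random array. Any dependence along a progression in this array is shown to come from exact multiplicative relations, as in Ledrappier's example \cite{Le}. A count of degrees of freedom then excludes such relations. Lemma 4 uses the contraction argument of exchangeability theory \cite{Ka}, and plays the role of Austin's extensions \cite{Au}. Lemma 6 is in the spirit of Toyoda's theorem on medial quasigroups \cite{To}, and borrows a device of Bravyi and Vyalyi \cite{BV}. The passage from pairwise to joint independence is also the subject of Rokhlin's problem, whose solution is announced in \cite{OA}; that work is not used.

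\head{Proof of Theorem 1.}
We assume Theorem 3 for now. Fix a smooth probability density $\varphi$ on $\T$ supported in $\{\|t\|>2/5\}$, where $\|t\|$ is the distance to $0$. Then $\sup_{j\ne0}|\hat\varphi(j)|<1$. Let $Q$ be a power of $2$. On $\Gamma=\Z_Q\times\T^Q\times\T^Q$ put
\[
w(m,v,v')=w_m(v,v')=\prod_{c\in\Z_Q}\varphi(v_c-v'_{c+m}).
\]
Each $w_m$ is a probability density. Its Fourier coefficient $\hat w_m(h,h')$ equals $\prod_c\hat\varphi(h_c)$ if $h'_{c+m}=-h_c$ for all $c$, and vanishes otherwise.

Call $\theta,\theta':\Z_Q\to\T$ \emph{generic} if their $2Q$ values are rationally independent modulo $\mathbb Q$. Then $g=(1,\theta,\theta')$ generates a dense subgroup of $\Gamma$, and we write $w(n)=w(ng)$. If $w(n)>0$, then
\begin{equation}\label{adm}
\|n(\theta(y)-\theta'(y+n))\|>2/5\qquad\text{for all }y\in\Z .
\end{equation}

\begin{lemma}
{\rm(a)} $\|w*\check w-1\|_{L^1(\Gamma)}\to0$ as $Q\to\infty$.

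{\rm(b)} For generic $\theta,\theta'$, \ $\limsup_N\sup_{\psi\in\cN_M}|\E_{n\le N}(w(n)-1)\psi(n)|\le C_M/Q$.
\end{lemma}

\begin{proof}
(a) Let $m$ have order $q$ in $\Z_Q$. The Fourier coefficients of $w_{m+m'}*\check w_{m'}$ are carried by the $m$-periodic $h$, and $h$ determines $h'$. Hence
\[
\|w_{m+m'}*\check w_{m'}-1\|_\infty\le\Bigl(\sum_j|\hat\varphi(j)|^{2q}\Bigr)^{Q/q}-1 ,
\]
which tends to $0$ uniformly for $q\ge\sqrt Q$. Fewer than $\sqrt Q$ values of $m$ remain, and for these the $L^1$ norm is at most $2$.

(b) Take $\psi$ in the compact family of (E) and $g_0\in\Gamma$. Expand $w(g_0+ng)-1$ as an absolutely convergent series indexed by $(h,h')\ne0$. Each term is a periodic sequence times a character of frequency $h\cdot\theta+h'\cdot\theta'$. By genericity and (E), its mean against $\psi$ vanishes unless $(h,h')$ lies in a subgroup $H\subset\Z^{2Q}$ of rank $r=O_M(1)$.

At most $|\operatorname{supp}h|$ values of $m$ have $\hat w_m(h,h')\neq0$, and $|\operatorname{supp}h|\prod_c|\hat\varphi(h_c)|^{1/2}$ is bounded. Therefore
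\[
\E_m|\hat w_m(h,h')|\le\frac CQ\prod_c|\hat\varphi(h_c)\hat\varphi(h'_c)|^{1/4}.
\]
The group $H$ projects injectively on some $r$ coordinates. So the sum of these bounds over $H$ is at most $CQ^{-1}(\sum_j|\hat\varphi(j)|^{1/4})^r$.

Thus the continuous function $(g_0,\psi)\mapsto(w(g_0)-1)\psi(0)$, on a compact dynamical system, has mean of modulus at most $C_M/Q$ along every orbit. Its integral against every invariant measure obeys the same bound. Weak limits of averages over long orbit segments are invariant measures, and (b) follows.
\end{proof}

\begin{lemma}
Fix $k$ and $\varepsilon>0$. For every large $Q$, all generic $\theta,\theta'$ and every large $N$, there is a nonempty set $B\subset[N]$ of integers satisfying \eqref{adm} such that
\begin{equation}\label{block}
\Bigl|\bigl(\E_{n\in B}-\E_{n\in[N]}\bigr)\,\E_{x\in[N]}\prod_{i=0}^kf_i(x+in)\Bigr|\le\varepsilon
\qquad\text{for all }f_i:\Z\to[-1,1].
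\end{equation}
\end{lemma}

\begin{proof}
Put $N_1=(k+1)N$. We may suppose that $f_0$ is supported in $[N]$ and the other $f_i$ in $[N_1]$. We first show that
\[
\Sigma=N^{-2}\sum_{n\le N}(w(n)-1)\sum_x\prod_if_i(x+in)
\]
is uniformly small. Take a prime $N'\in(2N_1,4N_1)$, and let $\mu$ be the probability density on $\Z_{N'}$ proportional to $w$ on $[N']$. Write $W=w*\check w$. Unique ergodicity of the rotation by $g$ gives, uniformly for $0\le n<N'$,
\[
\mu*\check\mu(n)=(1-n/N')\,W(ng)+(n/N')\,W((n-N')g)+o(1).
\]
Hence $\|\mu*\check\mu-1\|_1\le2\|W-1\|_1+o(1)$.

Given $\eta>0$, take $s,\delta$ from Theorem 3 with $\eta$ in place of $\varepsilon$, and then $M$ from (D). By Lemma 1(a), for large $Q$ and $N$ the theorem applies both to $\mu$ and to the constant density. We can therefore replace the $f_i$, one at a time, by restrictions to $[N_1]$ of members of $\cN_M$, changing $\Sigma$ by $O_k(\eta)$. For each $x$, the product is now a nilsequence in $n$, of degree and complexity $O_{k,M}(1)$, restricted to an initial interval. Lemma 1(b) gives
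\[
|\Sigma|\le O_k(\eta)+O_{k,M}(1/Q)+o(1),
\]
and this can be made less than $\varepsilon/2$.

Finally, select each $n\in[N]$ independently with probability $\varpi_n=w(n)/\|w\|_\infty$, and call the result $B$. Only degenerate cubes contribute to the expectation of $\|1_B-\varpi\|_{U^{k+1}(\Z_{N'})}^{2^{k+1}}$, which is thus $O_k(1/N)$. Also $|B|/N\to1/\|w\|_\infty$ in probability. By (C), for the forms $n,x,x+n,\dots,x+kn$, inequality \eqref{block} holds with probability tending to $1$.
\end{proof}

We construct by induction generic pairs $\theta_j,\theta_j'$ of periods $Q_1\mid Q_2\mid\cdots$, sets $B_j\subset[N_j]$, and finite sets $\varnothing=\Lambda_1\subset\Lambda_2\subset\cdots$. The set $B_j$ is given by Lemma 2 with $k=j$, $\varepsilon=1/j$ and $N_j\ge j$. All elements of $\Lambda_j\cup B_j$ will satisfy \eqref{adm} for $\theta_j,\theta'_j$.

At stage $j\ge2$, take $Q_j$ large. Choose a generic pair within $2^{-j}$ of $\theta_{j-1},\theta'_{j-1}$, so close that \eqref{adm} persists on $\Lambda_{j-1}\cup B_{j-1}$. Then choose $B_j$. There are arbitrarily large multiples $t$ of $Q_j$ for which all the $t\theta_j(c)$ and $t\theta_j'(c)$ are as close to $0$ as we wish. For such $t$ the elements of $t+B_{j-1}$ satisfy \eqref{adm}. Form $\Lambda_j$ by appending to $\Lambda_{j-1}$ exactly $j|B_j|$ such translates, each to the right of everything before it. Put $\Lambda=\bigcup\Lambda_j$.

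Let $f_1,\dots,f_k$ be real functions bounded by $1$ on a measure-preserving system, and let $j\ge k$. Apply \eqref{block} to the sequences $x\mapsto f_i(T^{x+it}\omega)$, with an arbitrary $|f_0|\le1$, and integrate in $\omega$. For every $t$ this gives
\[
\Bigl\|\bigl(\E_{n\in t+B_j}-\E_{n\in t+[N_j]}\bigr)\prod_{i=1}^kT^{in}f_i\Bigr\|_1\le1/j .
\]
By (A), the averages over the successive blocks $t+B_j$ of $\Lambda$ tend to the usual limit in $L^1$, hence in $L^2$. Each such block is preceded by at least $j|B_j|$ elements of $\Lambda$, so an incomplete block is negligible. Thus $\Lambda$ is good for powers.

Let $\theta,\theta':\Z\to\T$ be the limits of $\theta_j,\theta_j'$. Then $\|\lambda(\theta(y)-\theta'(y+\lambda))\|\ge2/5$ for all $\lambda\in\Lambda$ and all $y$. Cut $\T$ into five equal half-open arcs, and colour $(x,y)$ by the arcs containing $x\theta(y)$ and $x\theta'(y)$. In a monochromatic square of side $\lambda$, the lower side gives $\|\lambda\theta(y)\|<1/5$ and the upper side gives $\|\lambda\theta'(y+\lambda)\|<1/5$. So $\lambda\notin\Lambda$.

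For the last assertion, let $T,S$ be the two shifts and $\nu$ an invariant measure on the orbit closure of the colouring. Let $E$ prescribe at the origin a colour of positive probability. \qed

\head{Proof of Theorem 2.}
Add to $\Lambda$ intervals $[M_i,M_i']$ that cut no block, where $M_1<M'_1<M_2<\cdots$ increases fast enough. The new sequence is a succession of blocks and long intervals. It is good for powers by (A) and the preceding argument. The averages of $a(n)$ over its elements below $M_i$ tend to $0$. By (B), those over its elements up to $M_i'$ stay away from $0$. \qed

\head{Proof of Theorem 3: the limiting array.}
It suffices to prove the theorem with the modulus outside the average in $n$. Indeed, with $\Delta_hf=f\cdot f(\cdot+h)$,
\[
\Bigl|\E_x\prod_if_i(x+in)\Bigr|^2=\E_h\E_x\prod_i\Delta_hf_i(x+in),\qquad
\E_h\|\Delta_hf\|_{U^s}^{2^s}=\|f\|_{U^{s+1}}^{2^{s+1}} .
\]
Suppose that this weaker statement fails. We get a sequence of primes $N\to\infty$, densities with $\|\mu*\check\mu-1\|_1\to0$, and vectors $f=(f_i)$, such that all Gowers norms of one component $f_{i_0}$ tend to $0$ while $|\E_{x,n}\mu(n)\prod f_i(x+in)|\ge\varepsilon$. The nontrivial Fourier coefficients of $\mu$ tend uniformly to $0$. So for each integer $s\ne0$, uniformly in $|g|,|g'|\le1$,
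\begin{equation}\label{mix}
\E_{x,n}\,\mu(n)g(x)g'(x+sn)=\E g\,\E g'+o(1).
\end{equation}

Let $J$ be a countably infinite set of \emph{directions}, and $\Z^{(J)}$ the free abelian group with basis $(e_j)$. Take $x$ uniform and $d_j$ of density $\mu$, all independent. Along a subsequence, the law of the array
\[
\xi(v)=f\Bigl(x+\sum v_jd_j\Bigr),\qquad v\in\Z^{(J)},
\]
converges weakly to a law $\PP$. The substitutions $\xi(v)\mapsto\xi(v+c)$, and $\xi(v)\mapsto\xi(\pi v)$ for injections $\pi:J\to J$, preserve this law. We denote their actions on functions by $T^c$ and $\pi$, and write $T_b=T^{e_b}$.

Let $\sigma(U)$ be the $\sigma$-algebra generated by the $\xi(v)$, $v\in U$. Put $\cF_K=\sigma(\Z^{(K)})$ and $\cB_b^s=\sigma\{v:v_b=s\}$. A \emph{local} function $u$ is a continuous function of finitely many $\xi(v)$; before the limit it is a function $u(x,d)$. A direction is \emph{fresh} if the local functions under consideration do not involve it.

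Let $\cI$ be the $\sigma$-algebra of translation-invariant events. For local $u,u'$, fresh $b\ne b'$ and $s\ne0$,
\begin{equation}\label{inv}
\E\bigl(T_b^su\cdot T_{b'}^su'\bigr)=\lim\E_d(\E_xu\,\E_xu')=\E\bigl(\E(u|\cI)\,\E(u'|\cI)\bigr).
\end{equation}
The first equality follows from \eqref{mix}. It shows that the averages of $T_b^su$ over $b$ converge in $L^2$, and that those of $T_b^s(u-T^cu)$ tend to $0$. So the limit is invariant and equals $\E(u|\cI)$, which gives the second equality.

For real local $u$ and distinct fresh $b_1,\dots,b_s$, repeated use of \eqref{mix} gives
\[
\sn u_s^{2^s}:=\lim\E_d\|u(\cdot,d)\|_{U^s}^{2^s}=\E\prod_{\omega\in\{0,1\}^s}T_{b_1}^{\omega_1}\cdots T_{b_s}^{\omega_s}u .
\]
This seminorm is dominated by the $L^{2^s}$ norm, so it extends to bounded real functions. It is invariant under all $T^c$ and $\pi$. For an infinite set $J_1\subset J$ put
\[
\cZ=\bigcap_{K\text{ finite}}\ \bigvee_{b\in J_1\setminus K}\cB_b^1 .
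\]

\begin{lemma}
{\rm(a)} $\E(u|\cZ)=0$ if and only if $\sn u_s=0$ for all $s$. Hence $\cZ$ does not depend on $J_1$ and contains $\cI$, and $\E(\cdot|\cZ)$ commutes with all $T^c$ and $\pi$. In particular it preserves $\cF_K$-measurability when $K$ is infinite.

{\rm(b)} For each $b$, the $\cB_b^s$, $s\in\Z$, are pairwise independent given $\cZ$.

{\rm(c)} For $b\ne b'$, the $(T_bT_{b'}^{-1})^s\cF_{J\setminus\{b,b'\}}$, $s\in\Z$, are jointly independent given $\cZ$.
\end{lemma}

\begin{proof}
(a) Let $u$ be local with $|u|\le1$. In the formula for $\sn u_s$, send the $b_j$ to infinity in $J_1$. The factors with $\omega\ne0$ are measurable for $\bigvee_j\cB^1_{b_j}$, so $\sn u_s^{2^s}\le\|\E(u|\cZ)\|_1$. By approximation this holds for all $|u|\le1$.

Conversely, if $u$ is local, the $b_j$ are fresh, and $g_j$ is $\cB^1_{b_j}$-measurable with $|g_j|\le1$, then
\begin{equation}\label{cs}
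|\E(u\,g_1\cdots g_s)|\le\sn u_s .
\end{equation}
To see this take the $g_j$ local. After replacing $x$ by $x-\sum d_{b_j}$, the factor $g_j$ no longer depends on $d_{b_j}$. Apply Cauchy--Schwarz in each $d_{b_j}$, and then \eqref{mix}.

Now suppose that all $\sn u_s$ vanish, and let $z$ be a unit vector of $L^2(\cZ)$. Approximate $u$ within $\eta$ in $L^2$ by a local $u_1$. Approximate $z$ within $\eta$ by a finite linear combination $z_1$ of products $g_1\cdots g_s$ whose directions $b_j$ are fresh for $u_1$. For every permutation $\pi$ fixing the directions of $u_1$ we have $\E(uz)=\E(u\,\pi z_1)+O(\eta)$. Take a much better local approximation $u_2$ of $u$ in $L^{2^s}$, and choose $\pi$ so that the $\pi b_j$ are fresh for $u_2$. By \eqref{cs}, $\E(u\,\pi z_1)$ is then as small as we wish. So $\E(uz)=0$.

The remaining assertions follow because $\sn u_1=\|\E(u|\cI)\|_2$, and because $T^c$ and $\pi$ map $L^2(\cZ)$ and its orthogonal complement into themselves.

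(b), (c) Let $R=T_b$ in case (b) and $R=T_bT_{b'}^{-1}$ in case (c). Consider $\prod_sR^su_s$, where the $u_s$ are local, bounded by $1$, and do not involve the directions of $R$. Suppose there are $L+1$ factors, with $L=1$ in case (b). Then
\[
\Bigl[\!\!\Bigl[\prod_sR^su_s\Bigr]\!\!\Bigr]_t^{2^t}=\lim\E_{d,h}\E_{x,n}\prod_s\Delta_{h_1}\cdots\Delta_{h_t}u_s(x+sn,d)\le\min_s\sn{u_s}_{t+L}^{2^t}.
\]
Here $n$ may be taken uniform: by \eqref{mix} in case (b), and by the hypothesis on $\mu*\check\mu$ in case (c). The inequality is (C) followed by H\"older's inequality. It extends to measurable $u_s$. So the product is orthogonal to $\cZ$ whenever one factor is, which is the asserted independence.
\end{proof}

We shall prove, for all $k\ge2$:
\begin{equation}\tag{$I_k$}
\text{for each $b$, any $k$ of the $\cB_b^s$ are independent given $\cZ$.}
\end{equation}
Since $\E(\xi_{i_0}(v)|\cZ)=0$, this gives $\E\prod_i\xi_i(ie_b)=0$, the desired contradiction.

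Lemma 3(b) is $(I_2)$. From now on we assume $(I_k)$, and suppose that $(I_{k+1})$ fails at the positions $0=s_0<s_1<\dots<s_k$.

We use twice the following consequence of Hoeffding's inequality. If $X_1,\dots,X_n$ are independent, centred and bounded by $1$, and $\mathcal V$ is a finite subset of the unit polydisc, then
\begin{equation}\label{hoef}
\E\max_{z\in\mathcal V}\Bigl|\sum z_jX_j\Bigr|\le C\sqrt{n\log(2|\mathcal V|)} .
\end{equation}

\head{Enlarging the conditioning.}
Split $J$ into two infinite sets $A$ and $F$. Give each $n\in F$ a \emph{type} $S_n\subset\Z\setminus\{0\}$ with $|S_n|<k$, so that every such set occurs infinitely often. Put $F_0=\{n\in F:S_n=\varnothing\}$, and
\[
\cY=\bigvee_{n\in F}\ \bigvee_{s\in S_n}\cB_n^s,\qquad \cA(X)=\sigma(X+\Z^{(F)})\quad\text{for }X\subset\Z^{(A)} .
\]
The directions of type $\{1\}$ show that $\cZ\subset\cY$.

\begin{lemma}
{\rm(a)} If $u$ is bounded and $\cF_{A\cup F_0}$-measurable, then $\E(u|\cY)=\E(u|\cZ)$.

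{\rm(b)} Let $I\subset A$ be finite, $X\subset\Z^I$, $b\in A\setminus I$, and $S\subset\Z\setminus\{0\}$ with $|S|<k$. If $u\in L^2(\cA(\Z^I))$, then
\[
\E\bigl(u\,\big|\,\cY\vee\cA(X+\Z e_b)\vee\cA(\Z^I+Se_b)\bigr)=\E\bigl(u\,\big|\,\cY\vee\cA(X)\bigr).
\]
\end{lemma}

\begin{proof}
(a) We may assume $\E(u|\cZ)=0$. We must show $\E(ug)=0$ for $g=\prod_{n\in F_1}\prod_{s\in S_n}g_{n,s}$, where $F_1\subset F\setminus F_0$ is finite and $g_{n,s}$ is the indicator of an event of $\cB_n^s$.

Reindex the array so that each $n\in F_1$ is replaced by $t$ directions $(n,1),\dots,(n,t)$. Consider the vectors $p=(p_{n,i})$ such that, for each $n$, one entry $p_{n,i_n}$ is $0$ and the others lie in $S_n$. Their number is $m=\prod_nt|S_n|^{t-1}$. Let $\pi_p$ send $n$ to $(n,i_n)$ and fix the directions outside $F_1$. Then
\[
\E(ug)=\frac1m\,\E\sum_pT^pu\cdot T^p\pi_pg .
\]
By $(I_k)$, applied in one new direction after another, the $T^pu$ are independent and centred given $\cZ$. The indicator $T^p\pi_pg_{n,s}$ depends on the row $p_n$ only through $p_n+se_{(n,i_n)}\in S_n^t$. So there are at most $k^2|F_1|m/t$ distinct indicators, and the vector $(T^p\pi_pg)_p$ takes at most $2^{k^2|F_1|m/t}$ values. By \eqref{hoef}, $\E(ug)=O(t^{-1/2})$. Let $t\to\infty$.

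(b) Take $u$ local. Give $b$ the type $S$, and the other elements of $A\setminus I$ the type $\varnothing$. Let
\[
U=\{v:\ v|_I\in X,\ \text{ or }v_n\in S_n\text{ for some }n\notin I\}.
\]
There is a bijection $\pi:J\to I\cup F$ which fixes $I$ and the directions of $u$, and preserves types. Then $\pi u=u$, so the projections of $u$ on $\sigma(U)$ and $\sigma(\pi U)$ have the same norm. Since $\pi U=U\cap\Z^{(I\cup F)}\subset U$, these projections are equal. Both $\sigma$-algebras in the statement lie between $\sigma(\pi U)$ and $\sigma(U)$.
\end{proof}

Let $y$ be the collection of coordinates generating $\cY$, let $Y$ be the space in which it varies, and let $\PP_y$ be the conditional law of the array. Translations by $\Z^{(A)}$ and permutations of $A$ act on $Y$ and respect this disintegration. Put $H_X=L^2(\cA(X),\PP_y)$, with complex scalars, and let $E_X$ be the orthogonal projection on $H_X$.

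For almost every $y$ the following holds. Let $I\subset A$ be finite, $b\in A\setminus I$, $c\in\Z^{(A)}$, and let $X\subset c+\Z^I$ be finite. Let $S\subset\Z$ with $|S|\le k$. Then the $\cA(c+\Z^I+se_b)$, $s\in S$, are independent, and
\begin{equation}\label{mult}
E_{X+\Z e_b}\prod_{s\in S}u_s=\prod_{s\in S}E_{X+se_b}u_s\qquad(u_s\in H_{c+\Z^I+se_b}).
\end{equation}
Indeed, Lemma 4(b) lets us replace bounded $u_s$ by their projections one at a time, and the case $X=\varnothing$ is the independence. Countably many identities suffice, by density.

\head{Proof that dependence comes from exact relations.}
Call the points of $\Z^{(A)}$ \emph{vertices}. A \emph{line} of direction $a\in A$ is a tuple $\ell=(c_0,\dots,c_k)$ with $c_i=c_0+s_ie_a$; we say that $c_i$ is in position $i$. By independence, the form $\Phi_\ell(u_0,\dots,u_k)=\E_y\prod u_i$, $u_i\in H_{c_i}$, has norm at most $1$. A \emph{relation} on $\ell$ is a tuple of unimodular $\chi_i\in H_{c_i}$ whose product is constant. We identify unimodular functions that differ by a constant factor.

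\begin{lemma}
Let $\cD_0,\dots,\cD_k$ be $\sigma$-algebras, any $k$ of which are independent. Let $R$ be an operator on $L^2$, with $0\le R\le1$, which commutes with complex conjugation and preserves each $L^2(\cD_i)$. Suppose that $R\prod_{j\ne i}u_j=\prod_{j\ne i}Ru_j$ for all $i$ and all $u_j\in L^2(\cD_j)$. Denote by $R_i\Phi$ the form $\Phi=\E\prod u_j$ with $R$ applied to its $i$-th argument. Then $R_i\Phi=R_j\Phi=R_j^2\Phi$ for all $i,j$.
\end{lemma}

\begin{proof}
Symmetry of $R$ gives $R_i\Phi=(\prod_{j\ne i}R_j)\Phi$. So $R_i^2\Phi$ does not depend on $i$. The $R_i$ commute, so the same holds for every polynomial in $R_i^2$. Approximating the square root gives $R_i\Phi=R_j\Phi$. Hence $R_j\Phi=R_j^k\Phi$. Finally $R-R^k=(R-R^2)(1+\dots+R^{k-2})$, and the last factor is invertible.
\end{proof}

\begin{lemma}
For almost every $y$, each $H_c$ has an orthonormal basis with the following properties.

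{\rm(a)} For every line $\ell$ through $c$, each basis vector either belongs to a relation on $\ell$ or is orthogonal to $H_{\ell\setminus c}$. All members of relations are basis vectors, and a relation on $\ell$ is determined by any one of its members.

{\rm(b)} Fix a relation of direction $a$, a direction $b\ne a$ and a position $i$. Either all members of the relation, or none, occur in position $i$ in a relation of direction $b$.

{\rm(c)} If $\chi$ is in position $0$ in a relation of direction $a$, let $p_a^i\chi$ be the member in position $i$. If $a\neq b$ and $p_a^i\chi$, $p_b^j\chi$ are defined, then $p_b^jp_a^i\chi=p_a^ip_b^j\chi$.
\end{lemma}

\begin{proof}
Fix a line $\ell$ of direction $a$, and its vertex $c$ in position $i$. For a vertex $v$ and $b\in A$, let $\ell_v^b$ be the line of direction $b$ with $v$ in position $i$. Put $D_v^b=E_vE_{\ell^b_v\setminus v}$, a positive contraction of $H_v$. We need two facts.

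(i) \emph{If $\ell'$ has direction $a'\ne b$, then applying $D_v^b$ to the argument of $\Phi_{\ell'}$ at $v$ gives the same form for all $v\in\ell'$.} This is Lemma 5 for $R=E_{v+\Z e_{a'}}E_{(\ell_v^b\setminus v)+\Z e_{a'}}$ on $H_{v+\Z e_{a'}}$. Its hypotheses follow from \eqref{mult}.

(ii) \emph{If $D_c^bu=0$ for all but finitely many $b$, then $D^a_cu=0$.} By translation take $c=0$. For a local $\cF_F$-measurable $u$, the norms $\|D_0^bu\|$, $b\in A$, are exchangeable functions of $y$. Hence $\|D_0^au\|\le\limsup_b\|D_0^bu\|$ almost surely. By density this holds for all $u\in H_0$ simultaneously.

For $c'\in\ell\setminus c$, let $M$ be the restriction of $E_{\ell\setminus\{c,c'\}}$ to $H_{\{c,c'\}}=H_c\otimes H_{c'}$, and let $\rho=M^*M$. Let $\rho'$ be either the identity, or the operator on $H_c\otimes H_{c''}$ obtained in the same way from a line $\ell'$ through $c$ and $c''$. We allow $\ell'=\ell$ and $c''=c'$. We claim that
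\[
R=\rho\rho'\rho,\quad\text{acting on }H_c\otimes H_{c'}\otimes H_{c''},\quad\text{is a projection.}
\]

Let $b$ differ from the directions of $\ell$ and $\ell'$. Write $D,D',D''$ for $D_c^b,D^b_{c'},D^b_{c''}$ acting on the three factors. By (i), $MD=MD'=\tilde DM$, where $\tilde D$ is $D_v^b$ at a third vertex of $\ell$. So $\rho D=\rho D'$ is self-adjoint, and $\rho$ commutes with $D$ and $D'$. The same holds for $\rho'$ with $D,D''$. Therefore $DR=D'R=D''R$. (When $\rho'$ is the identity, omit the third factor throughout.)

In the definition of $R$, replace every set of vertices $X$ by $X+\Z e_b$. This gives an operator on $L^2$ of the product of the three probability spaces $(\cA(v+\Z e_b),\PP_y)$, $v=c,c',c''$. Let $\cD_j$ be the product of the three $\sigma$-algebras $\cA(v+(s_j-s_i)e_b)$. By \eqref{mult}, the new operator satisfies the hypotheses of Lemma 5, and equals $R$ on $L^2(\cD_i)$. So the range of $R-R^2$ is orthogonal to $L^2(\bigvee_{j\ne i}\cD_j)$. That is,
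\[
0=DD'D''(R-R^2)=D^3(R-R^2).
\]
Thus $D^b_c(R-R^2)=0$, and by (ii) $D_c^a(R-R^2)=0$. But $\rho$ vanishes on $\ker D_c^a\otimes H_{c'}$, so the range of $R-R^2$ is also orthogonal to the kernel of $D_c^a$. This proves the claim.

Taking $\rho'=1$ shows that every $\rho$ is a projection. In general
\[
\|(1-\rho)\rho'\rho\|^2=\|R-R^2\|=0,
\]
so $\rho$ and $\rho'$ commute.

Put $M_hu=M(u\otimes h)$. The operators $M_h^*M_{h'}$ on $H_c$ are the matrix entries of $\rho$ in its second factor. So they all commute, for all lines through $c$ and all $c'$. They are compact: if $u$ and $G$ run over orthonormal bases of $H_c$ and $H_{\ell\setminus\{c,c'\}}$, the products $u\bar G$ are orthonormal, and Bessel's inequality bounds the Hilbert--Schmidt norm of $M_h$ by $\|h\|$. The family is closed under adjoints. We take a common orthonormal eigenbasis.

(a) Let $\chi$ be a basis vector not orthogonal to $H_{\ell\setminus c}$. Then $\rho$ preserves $\chi\otimes H_{c'}$ and does not vanish on it. So $\rho$ fixes some unit vector $\chi\otimes h$, which means that $\chi h=G\in H_{\ell\setminus\{c,c'\}}$. The variables $\chi,h,G$ are pairwise independent. Conditioning $|\chi||h|=|G|$ on $\chi$, and on $h$, gives $|\chi|=|h|=1$. Thus $\chi=\bar hG$. This holds for each $c'$, so $\chi$ is an elementary tensor in $\bigotimes_{c'\ne c}H_{c'}$, and belongs to a relation.

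For two relations on $\ell$, the numbers $t_j=|\langle\chi_j,\chi'_j\rangle|$ satisfy $t_j=\prod_{l\ne j}t_l$. They are therefore all $0$ or all $1$. A member of a relation has a nonzero coefficient on some basis vector. That vector belongs to a relation on $\ell$, so it equals the given member.

(b) By (a), $D_v^b$ fixes the basis vectors that belong to relations on $\ell_v^b$, and annihilates the others. Apply (i).

(c) Both sides are defined, by (b). Up to constants, $\chi$ equals both $\prod_{i,j\ge1}p_b^jp_a^i\chi$ and $\prod_{i,j\ge1}p_a^ip_b^j\chi$. The $k^2$ vertices involved carry independent $\sigma$-algebras, so the factors agree.
\end{proof}

\head{Proof that finite sets of relations match on most lines.}
Since $(I_{k+1})$ fails, there are real $|u_i|\le1$, not involving the direction $a$, with
\[
\E(u_0|\cZ)=0,\qquad \E\Bigl(\prod_iT_a^{s_i}u_i\Bigm|\cZ\Bigr)\ne0 .
\]
After an injection of $J$, we may suppose that $a\in A$ and that the $u_i$ are $\cF_{F_0}$-measurable. Recall that $\cZ\subset\cY$. By Lemma 6(a), with positive probability there is $\chi\in H_0$ such that $p_a^1\chi$ is defined and $\E_y(u_0\bar\chi)\neq0$.

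We use $T^c$ to identify $H_0$ at the point $T^cy$ with $H_c$ at the point $y$. Say that a line \emph{matches} sets $L_0,\dots,L_k$, attached to its vertices, if every $\chi\in L_0$ belongs to a relation on the line, and the members in position $i$ of these relations form exactly $L_i$.

\begin{lemma}
There are a translation-invariant probability $\PP'$ on $Y$, carried by any prescribed set of full measure, finite sets $L_i(y)$ of basis vectors of $H_0$, constants $\delta>0$ and $K$, and distinct $a_1,a_2,\ldots\in A$, such that:

{\rm(a)} the line from $0$ in direction $a_j$ matches the sets $L_i(T_{a_j}^{s_i}y)$, $0\le i\le k$, with $\PP'$-probability tending to $1$ as $j\to\infty$;

{\rm(b)} with $\PP'$-probability at least $\delta$, we have $|L_0(y)|\le K$ and $|\E_y(u_0\bar\chi)|\ge\delta$ for some $\chi\in L_0(y)$.
\end{lemma}

\begin{proof}
Fix a sequence of local $\cF_F$-measurable functions that is dense in every $H_0$. Label each $\chi\in H_0$ belonging to a relation by the index of the first function within $1/2$ of a unimodular multiple of $\chi$. Distinct $\chi$ are orthogonal, so they have distinct labels. Then $(y,\chi)\mapsto(T_a^{s_i}y,p_a^i\chi)$ is a partial injection of $Y\times\N$, preserving the product of $\PP$ and counting measure. It is measurable because relations form a Borel set, being the tuples of unit vectors with $|\Phi_\ell|=1$, and projections of Borel sets are measurable.

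Let $V_a^i$ be composition with this map on real $L^2(Y\times\N)$, with value $0$ off its domain. Let $U_a^i$ be the adjoint. For $i=0$ both are multiplication by the indicator of the domain. By Lemma 6(b) and (c), $U_a^i$ commutes with $V_b^1$ when $a\ne b$.

If $G$ involves only finitely many directions, the $V_b^1G$ with $b$ fresh have equal pairwise inner products. So the averages of $V_b^1$ over $b\in A$ converge strongly to a contraction $W$. It commutes with every $U_a^i$. It also commutes with multiplication by $\cI$-measurable functions, so it decomposes into operators $W_\iota$ on the components $\PP^\iota$ of $\PP$ over $\cI$.

Let $\Pi_M$ be the restriction to labels at most $M$. \emph{Then $\Pi_MW_\iota\Pi_M$ is compact for almost every $\iota$.} Indeed, each matrix entry $W'$ of $W$ is the limit of the averages of $g\mapsto\kappa_bT_b^{s_1}g$, where $\kappa_b$ indicates that $p_b^1$ sends one given label to another. For local $g_j,g'_j$ on $Y$ and fresh $b\neq b'$,
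\[
\Bigl|\sum_j\langle W'g_j,W'g_j'\rangle\Bigr|
=\Bigl|\E\Bigl(\kappa_b\kappa_{b'}\sum_jT_b^{s_1}g_j\,T_{b'}^{s_1}g_j'\Bigr)\Bigr|
\le\Bigl\|\sum_jg_j\otimes g'_j\Bigr\|_{L^2(\int\PP^\iota\otimes\PP^\iota)} ,
\]
by Cauchy--Schwarz and \eqref{inv}. So $W'^*W'$ has a square-integrable kernel on almost every component, which proves the compactness.

By the paragraph before the lemma, we can find $\gamma>0$, a set
\[
\Theta=\{(y,\chi):\ \chi\text{ has a given label},\ |\E_y(u_0\bar\chi)|\ge\gamma\},
\]
and the indicator $G$ of one label, such that $\int_\Theta V_a^1G>0$. Put $\bar G=WG\ge0$. By exchangeability, $\int_\Theta\bar G=\int_\Theta V_a^1G$ and $\int_\Theta\bar G\,V_a^1G=\int_\Theta\bar G^2>0$. So $U_a^0\bar G$ is positive on a non-null part of $\Theta$.

Consider the vectors $\mathbf G_b=(U_b^i\bar G)_{0\le i\le k}=(WU_b^iG)_{0\le i\le k}$. \emph{On almost every component, $\mathbf G_a$ is a cluster point of the family $(\mathbf G_b)_{b\in A}$.} To see this, fix $\eta>0$. Choose $M$ so that $(\Pi_MW\Pi_MU_b^iG)_i$ is within $\eta^2$ of $\mathbf G_b$ in $L^2$; the same $M$ serves for all $b$. Call $b$ regular on a component if the error there is at most $\eta$. This has probability at least $1-\eta^2$.

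By compactness, the $\mathbf G_b$ with $b$ regular are covered by finitely many sets of diameter $3\eta$. Hence only finitely many $b$ are regular and have just finitely many $b'$ with $\|\mathbf G_b-\mathbf G_{b'}\|\le3\eta$. The probability that a given $b$ is such an index does not depend on $b$, so it is $0$. Letting $\eta\to0$ proves the assertion.

Let $\PP'$ be a typical component on which $U_a^0\bar G$ is positive on a non-null part of $\Theta$. Choose distinct $a_j$ with $\mathbf G_{a_j}\to\mathbf G_a$ on this component. Take $\tau>0$ so that the sets $\{U_a^i\bar G=\tau\}$ are null, and so small that $\{U_a^0\bar G>\tau\}$ meets $\Theta$ in positive measure. Put $L_i=\{U_a^i\bar G>\tau\}$. These sets have finite measure, so their fibres $L_i(y)$ are finite, and (b) follows.

Finally, $p_{a_j}^i$ maps $\{U_{a_j}^0\bar G>\tau\}$ onto $\{U_{a_j}^i\bar G>\tau\}$. These sets converge in measure to $L_0$ and $L_i$, which gives (a).
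\end{proof}

\head{End of the proof of Theorem 3.}
Let $t=2(k+2)$ and let $n$ be large. Take $t$ of the directions $a_j$, to be chosen below, and rename them $1,\dots,t$. Consider the box of $n^{k+2}$ vertices
\[
\mathcal C=\Bigl\{\sum_{l=1}^{k+2}m_l(e_{2l-1}-e_{2l}):\ 1\le m_l\le n\Bigr\}\subset\Z^t .
\]
By Lemmas 3(c) and 4(a), for almost every $y$ the variables $T^cu_0$, $c\in\mathcal C$, are independent and centred under $\PP_y$, for all such boxes. We prescribe this, and the conclusions of Lemma 6, in Lemma 7.

Call $\sum c_j$ the \emph{height} of $c\in\Z^t$. Suppose for the moment that every line of $\Z^t$ starting at height $0$ matches the sets $L_i(T^{c_i}y)$. We define sets $L^\alpha(c)$, for $\alpha\in\Z_{\ge0}^k$ and $c$ of height $\sum\alpha_is_i$, such that
\begin{equation}\label{prop}
p_j^i\text{ maps }L^\alpha(c)\text{ bijectively onto }L^{\alpha+\epsilon_i}(c+s_ie_j)\qquad(1\le i\le k,\ 1\le j\le t).
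\end{equation}
Here the $\epsilon_i$ are the unit vectors. Start with $L^0(c)=L_0(T^cy)$ and $L^{\epsilon_i}(c)=L_i(T^cy)$, and proceed by induction on $|\alpha|=\sum\alpha_i$.

For $|\alpha|\ge2$, each pair $(j,i)$ with $\alpha_i\ge1$ proposes the value $p_j^iL^{\alpha-\epsilon_i}(c-s_ie_j)$ for $L^\alpha(c)$. Suppose that $j\ne j'$ and $\epsilon_i+\epsilon_{i'}\le\alpha$. Apply Lemma 6(c) to the elements of $L^{\alpha-\epsilon_i-\epsilon_{i'}}(c-s_ie_j-s_{i'}e_{j'})$. It shows that the proposals of $(j,i)$ and $(j',i')$ are defined and equal. As $t\ge3$, these comparisons connect all the pairs. This proves \eqref{prop}.

We need \eqref{prop} only for $|\alpha|\le2tn$ and in a bounded region. That uses the matching of finitely many lines, whose number does not depend on the chosen directions. By Lemma 7(a) and invariance of $\PP'$, we can choose the directions so that all these lines match with probability greater than $1-\delta/2$. Hence there is a $y$ for which they all match, and for which the event of Lemma 7(b) holds at $T^cy$ for all $c$ in a set $\mathcal C'\subset\mathcal C$ with $|\mathcal C'|\ge\delta n^{k+2}/2$. For $c\in\mathcal C'$ choose $\chi_c\in L^0(c)$, and its constant factor, so that $\E_y(T^cu_0\cdot\bar\chi_c)\ge\delta$. Then
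\begin{equation}\label{low}
\E_y\sum_{c\in\mathcal C'}T^cu_0\cdot\bar\chi_c\ \ge\ \delta^2n^{k+2}/2 .
\end{equation}

Now expand each $\chi_c$ as follows. Whenever a factor $\chi$ sits at a vertex whose $j$-th coordinate is less than $n$, replace it by the conjugate of $\prod_{i\ge1}p_j^i\chi$, which equals $\chi$ up to a constant. After at most $2tn$ rounds, all factors sit in $[n,n+s_k)^t$. This is where it matters that a progression is one-dimensional: the number of terminal vertices does not grow with $n$.

By \eqref{prop}, the terminal factors lie in at most $s_k^t(2tn+1)^k$ sets $L^\alpha(c')$, each of size at most $K$. So every $\chi_c$ is a constant times a monomial, of degree at most $k^{2tn}$, in the same $O(n^k)$ unimodular functions and their conjugates. For fixed $\eta>0$, the range of the random vector $(\chi_c)_{c\in\mathcal C'}$ therefore has an $\eta$-net, in the supremum norm, of cardinality $\exp O(n^{k+1})$. By \eqref{hoef}, the left side of \eqref{low} is at most
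\[
\eta\,n^{k+2}+O(n^{k+3/2}).
\]
For $\eta=\delta^2/4$ and large $n$ this contradicts \eqref{low}. Hence $(I_{k+1})$ holds, and Theorem 3 is proved. \qed

\head{Remarks on correlation sequences and on random sets.}

Every nilsequence is a uniform limit of correlation sequences of powers of one transformation \cite{Fr2}. So every nilsequence has the same mean along $\Lambda$ as along $\N$, and likewise for the sequence of Theorem 2. Good distribution in nilsystems therefore implies neither recurrence nor convergence for three commuting transformations.

Equality of the two means is preserved by uniform limits and by bounded integral combinations. It fails for $a(n)$, by (B). Thus $a(n)$ is not a uniform limit of bounded integral combinations of nilsequences, or of correlation sequences of powers of any order. Bri\"et and Green \cite{BG} obtained an obstruction to approximation by nilsequences of bounded complexity, for one transformation. By Leng's theorem \cite{Leng}, $a(n)$ is a generalized nilsequence plus a sequence tending to $0$ in density. The second term cannot be neglected, even along a sequence as well distributed as $\Lambda$.

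The colouring uses both horizontal sides of the square. Must a sequence that is good for powers give recurrence for corners $\{(x,y),(x+\lambda,y),(x,y+\lambda)\}$? This is not decided here. Nor is the question, raised in \cite{Fr}, whether the random sequences with $n\varpi_n\to\infty$ are good for commuting transformations. Theorem 1 shows that no general principle reduces that question to the case of powers.

\renewcommand{\refname}{\normalfont\itshape References}
\end{document}
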